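\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\tp{\operatorname{tp}}
\def\Av{\operatorname{Av}}
\def\SL{\operatorname{SL}}
\def\ex{\operatorname{ex}}
\def\fs{\operatorname{fs}}
\def\stab{\operatorname{Stab}}
\def\Mfs{\mathfrak{M}^{\fs}_{x}(\cG,G)}

\title{Definable convolution and the big cell of an NIP group}
\author{Claude}
\date{Autonomous unpublished manuscript}

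\begin{document}

\begin{abstract}
We prove that every NIP group is locally a product of two amenable groups: each small subset of a saturated NIP group is contained in $B^{-}B^{+}$ for some type-definable, definably amenable subgroups $B^{-}$ and $B^{+}$. This is a counterpart, for arbitrary NIP groups, of the big cell in the Bruhat decomposition of a semisimple group. The two subgroups can be attached to any minimal left ideal in the convolution semigroup of finitely satisfiable Keisler measures, in such a way that over the base model all extreme points of the ideal are $B^{-}$-translates of a single $B^{+}$-invariant generically stable measure. The main tool is an independence theorem for overlapping products along random walks driven by minimal idempotent means.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an NIP theory expanding a group, $\cG$ a monster model of $T$, and $G \prec \cG$ a small model. If $\cG$ is definably amenable, then its invariant measures and its topological dynamics are described by the theory of Chernikov and Simon \cite{ChSi}. To go beyond this case, Chernikov and Gannon \cite{ChGan, ChGanII} studied the semigroup $\left(\Mfs, *\right)$ of Keisler measures finitely satisfiable in $G$ under definable convolution. They showed that every measure $\rho$ in a minimal left ideal satisfies
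\begin{equation}\label{eq:absorb}
\rho * \nu * \rho = \rho \quad \text{for all } \nu \in \Mfs .
\end{equation}
So every NIP group carries idempotent measures with a strong absorption property, and it is pointed out after \cite[Theorem 5.1]{ChGanII} that there is no evident relation between these idempotents and type-definable subgroups. Since then, minimal left ideals have been constructed from Ellis groups for all countable NIP groups \cite{CGK}, and Chernikov \cite{Che} has proved that \emph{generically stable} idempotents in NIP groups are the Haar measures of type-definable subgroups. The latter result does not reach the measures in \eqref{eq:absorb} when $\cG$ is not definably amenable.

The analysis of particular non-definably amenable groups has relied on splitting them into amenable pieces. The Iwasawa decomposition is used for $\SL_2(\mathbb{R})$ in \cite{GPP}, and a decomposition of the same shape is taken as a hypothesis in \cite{Jag}. Decompositions of this kind are known in o-minimal expansions of fields \cite{Con} and in $p$-adically closed fields \cite{PYZ}, where they come from the geometry of the underlying field. The purpose of this paper is to show that NIP alone forces such a splitting, and that \eqref{eq:absorb} is its source.

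\begin{theorem}\label{thm:intro}
Let $\cG$ be an NIP group and $G \prec \cG$ a small model. Then there are type-definable, definably amenable subgroups $B^{-}, B^{+} \leq \cG$ such that
\[ G \subseteq B^{-} B^{+}. \]
\end{theorem}

The group $\cG$ is definably amenable precisely when one factor is enough, so the theorem says that two factors always are. For $\SL_2(\mathbb{R})$ one can take two opposite Borel subgroups in generic position, and $B^{-}B^{+}$ is then the big Bruhat cell (Example \ref{ex:SL2}). The statement is false without NIP (Example \ref{ex:free}). We know of no earlier decomposition into amenable subgroups that is valid for all NIP groups. A result in a similar spirit for locally compact groups, with an unrelated proof, is Monod's Iwasawa decomposition for Gelfand pairs \cite{Mon}.

In Section \ref{sec:prelim} we collect the necessary material on Keisler measures, VC theory and means. In particular, we lift the measures in \eqref{eq:absorb} to means on the discrete group $G$ with the same absorption property.

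In Section \ref{sec:overlap} we prove the main technical result (Theorem \ref{thm:overlap}). Two observers look at the increments of a random walk driven by an absorbing mean, between two interlaced sets of times. Although their increments overlap, no formula can tell whether they are looking at the same walk. The idea that overlapping products should be independent is due to Chernikov \cite[Section 3]{Che}, who proved this for generically stable idempotents, using the symmetry and the bounded weight of Morley sequences. Neither property is available here, and we also need the observers to apply arbitrary, non-definable functions to what they see. We use instead an induction on the number of alternations between the observers. Its last step bounds a mean width, as in Ben Yaacov's work on random VC classes \cite{BY}.

In Section \ref{sec:congruence} we deduce that inserting group elements into such a walk changes its empirical distributions approximately by a single left translation (Proposition \ref{prop:congruence}). Inserting $c$ in the middle of the walk then factors $c$ into an element that almost fixes the past and an element that almost fixes the future.

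This alone gives subgroups that fix a measure on $\cG$, whereas definable amenability requires a measure on the subgroup itself. In Section \ref{sec:construction} we obtain one by comparing the walk with a tower of auxiliary walks. This gives a finitary form of the decomposition inside $G$ (Theorem \ref{thm:finite}), and then Theorem \ref{thm:intro} (see Theorem \ref{thm:main} for a more precise statement).

In Section \ref{sec:consequences} we return to the convolution semigroup. We show that, over $G$, all extreme points of a minimal left ideal lie in one orbit of the amenable group $B^{-}$ (Corollary \ref{cor:ideal}), and that every definable action is doubly transitive on a suitable family of measures (Corollary \ref{cor:double}). We end with examples and questions.

\section{Preliminaries}\label{sec:prelim}

We write $[n]$ for $\{1, \ldots, n\}$.

\subsection{Model theoretic setting}

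Throughout, $T$ is a complete NIP $\cL$-theory expanding a group, $\cG$ is a monster model, and $G \prec \cG$ is small. The proofs apply without change to a group definable in an arbitrary NIP theory. We use \cite{Sibook} as a general reference.

For a Keisler measure $\lambda \in \mathfrak{M}_x(\cG)$ and $g \in \cG$, the left translate $g\lambda$ is given by $(g\lambda)(\psi(x)) = \lambda(\psi(g \cdot x))$, and $\lambda g$ is defined similarly. We let $\stab(\lambda) := \{g \in \cG : g\lambda = \lambda\}$. A measure \emph{concentrates} on a type-definable set if it gives measure one to every definable superset. A type-definable subgroup $B$ is \emph{definably amenable} if some $\lambda \in \mathfrak{M}_x(\cG)$ concentrates on $B$ and satisfies $B \subseteq \stab(\lambda)$. A measure is \emph{generically stable} if it is definable over, and finitely satisfiable in, some small model. Finitely supported probability measures on $\cG$ are regarded as Keisler measures, and $\Av(\bar a) := \frac{1}{s}\sum_{i} \delta_{a_i}$ for $\bar a \in \cG^{s}$.

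\begin{fact}\label{fact:semigroup}
\begin{enumerate}
\item \cite{ChGan} The space $\Mfs$ is a compact Hausdorff semigroup under definable convolution. For each $\nu'$ the map $\nu \mapsto \nu * \nu'$ is continuous and affine, and $\delta_g * \nu' = g\nu'$ for $g \in G$. The finitely supported measures on $G$ are dense in $\Mfs$.
\item \cite[Theorem 5.1]{ChGanII} Every minimal left ideal $I$ of $\Mfs$ is closed and convex, and $\rho * \nu = \rho$ for all $\rho, \nu \in I$. In particular, every $\rho \in I$ satisfies \eqref{eq:absorb}.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:choquet}\cite[Propositions 1.4 and 1.5]{Phe}
Let $I$ be a compact convex subset of a locally convex space, and $\ex(I)$ its set of extreme points.
\begin{enumerate}
\item If $\rho \in \ex(I)$, then $\delta_{\rho}$ is the only regular Borel probability measure on $I$ with barycenter $\rho$.
\item If $I$ is the closed convex hull of $X$, then $\ex(I) \subseteq \overline{X}$.
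\end{enumerate}
\end{fact}

\subsection{Some facts from VC theory}

\begin{definition}
Let $\Delta$ be a finite set of $\cL$-formulas $\varphi(x;w)$. For $\alpha, \alpha' \in \mathfrak{M}_x(\cG)$ let
\[ d_{\Delta}(\alpha, \alpha') := \sup \left| \alpha(\varphi(g x h; c)) - \alpha'(\varphi(g x h; c)) \right|, \]
where the supremum is over $\varphi \in \Delta$, $g,h \in \cG$ and tuples $c$ from $\cG$.
\end{definition}

This is a pseudometric, and it is invariant under left and right translations. For tuples of fixed lengths and fixed $r \in \mathbb{R}$, the condition $d_{\Delta}(\Av(\bar a), \Av(\bar a')) \leq r$ is expressed by an $\cL$-formula in $\bar a, \bar a'$.

The next fact contains all that we use of NIP, apart from Fact \ref{fact:semigroup}. Part (1) is the Vapnik--Chervonenkis theorem \cite[Chapter 6]{Sibook}. Part (2) combines the Sauer--Shelah lemma with Massart's lemma \cite[Lemmas 6.10 and 26.8]{SB}, and one can take $r_m = \sqrt{2d\log(m+1)/m}$ for a suitable VC-dimension $d$.

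\begin{fact}\label{fact:VC}
\begin{enumerate}
\item For every $\Delta$ and $\eta > 0$ there is $s = s(\Delta, \eta)$ with the following property. If $\alpha$ is a finitely supported probability measure on $G$ and $a_1, \ldots, a_s$ are sampled independently from $\alpha$, then $d_{\Delta}(\Av(\bar a), \alpha) \leq \eta$ with probability at least $1 - \eta$.
\item Let $\varphi(x;y) \in \cL(G)$, where $x,y$ are finite tuples of variables. For $\sigma \in \{\pm 1\}^m$ and $\bar c \in (G^{y})^m$ put
\[ R(\sigma, \bar c) := \max_{a \in G^{x}} \frac{1}{m} \sum \left\{ \sigma_i : i \in [m],\ \models \varphi(a;c_i) \right\}. \]
Then there are $r_m \to 0$ such that $2^{-m} \sum_{\sigma} R(\sigma, \bar c) \leq r_m$ for all $\bar c$.
\end{enumerate}
\end{fact}

\subsection{Means and their convolution}

A \emph{mean} on a set $Z$ is a finitely additive probability measure on all subsets of $Z$. Every bounded function can be integrated against a mean, so there are no questions of measurability, and we use the language of probability freely. Only finitely many events will be intersected at a time. The product of two means is defined by
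\[ \int f \, d(\nu \times \nu') := \int \left( \int f(z,z') \, d\nu'(z') \right) d\nu(z). \]
The order of integration matters. However, it is immediate that the product is associative, has the expected marginals, and satisfies
\begin{equation}\label{eq:push}
(f \times f')_{*}(\nu \times \nu') = f_{*}\nu \times f'_{*}\nu'
\end{equation}
for arbitrary maps $f, f'$.

If $\Lambda$ is a group, then $\nu * \nu'$ denotes the push-forward of $\nu \times \nu'$ under multiplication. This makes the means on $\Lambda$ a compact convex semigroup, in which $\nu \mapsto \nu * \nu'$ is continuous and affine. Push-forward along a group homomorphism preserves $*$. The \emph{$\mu$-walk} of length $n$ is the sequence of partial products $u_1 \cdots u_t$, $t \in [n]$, where $(u_1, \ldots, u_n)$ has law $\mu \times \cdots \times \mu$.

\begin{definition}
A mean $\mu$ on a group $\Lambda$ is \emph{absorbing} if $\mu * \nu * \mu = \mu$ for every mean $\nu$ on $\Lambda$.
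\end{definition}

Taking $\nu = \delta_1$ shows that an absorbing mean is idempotent. For a mean $\mu$ on $G$, let $\pi(\mu) \in \Mfs$ be given by $\pi(\mu)(\psi) := \mu(\psi(\cG) \cap G)$.

\begin{lemma}\label{lem:absorbing}
\begin{enumerate}
\item Every group carries an absorbing mean.
\item If $\mu$ is absorbing and $\kappa$ is any mean, then $\kappa * \mu * \kappa$ is absorbing.
\item If $\rho$ lies in a minimal left ideal of $\Mfs$, then $\rho = \pi(\mu)$ for some absorbing mean $\mu$ on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L$ be a minimal left ideal in the semigroup of means. It is the set of left multiples of any of its elements, so it is compact and convex. Given $\kappa \in L$, the continuous affine map $\mu \mapsto \mu * \kappa$ has a fixed point in $L$ by the Markov--Kakutani theorem. Its fixed points in $L$ form a left ideal, so it fixes all of $L$. Now take $\mu \in L$ and $\kappa := \nu * \mu$.

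(2) We have $\kappa * \mu * (\kappa * \nu * \kappa) * \mu * \kappa = \kappa * \mu * \kappa$.

(3) The map $\pi$ is continuous and affine. By Fact \ref{fact:semigroup}(1) it is surjective, and $\pi(\kappa * \nu) = \pi(\kappa) * \pi(\nu)$ holds when $\kappa$ is finitely supported, hence for all $\kappa$ by continuity. Choose $\kappa$ with $\pi(\kappa) = \rho$ and an absorbing $\mu'$. Then $\mu := \kappa * \mu' * \kappa$ is absorbing, and $\pi(\mu) = \rho$ by \eqref{eq:absorb}.
\end{proof}

The following law of large numbers is needed only to relate the subgroups to a prescribed minimal left ideal.

\begin{lemma}\label{lem:LLN}
Let $I$ be a minimal left ideal of $\Mfs$, $\rho \in \ex(I)$, and $\mu$ an absorbing mean on $G$ with $\pi(\mu) = \rho$. If $(y_1, \ldots, y_N)$ is the $\mu$-walk, then for every $\psi(x) \in \cL(\cG)$,
\[ \EE \left( \Av(y_1, \ldots, y_N)(\psi) - \rho(\psi) \right)^2 \leq 1/N. \]
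\end{lemma}

\begin{proof}
Put $y_0 := 1$ and $\rho_N := \frac{1}{N} \sum_{t=0}^{N-1} y_t \rho \in I$. The quantity $D_t := \delta_{y_t}(\psi) - (y_{t-1}\rho)(\psi)$ depends on the first $t$ steps, and integrates to zero in the $t$-th step. Hence $\EE D_t = 0$, and $\EE D_s D_t = 0$ for $s < t$. As $|D_t| \leq 1$, this gives
\[ \EE \left( \Av(y_1, \ldots, y_N)(\psi) - \rho_N(\psi) \right)^2 \leq 1/N. \]
Since $\mu$ is idempotent, $\EE \rho_N(\psi) = \rho(\psi)$ for all $\psi$. So the functional $f \mapsto \EE f(\rho_N)$ on $C(I)$ is given by a regular Borel probability measure with barycenter $\rho$. By Fact \ref{fact:choquet}(1), $\EE(\rho_N(\psi) - \rho(\psi))^2 = 0$, and the lemma follows from the triangle inequality.
\end{proof}

\section{Overlapping products in NIP groups}\label{sec:overlap}

In this section and the next one, we fix an abstract group $\Gamma$ and an absorbing mean $\mu$ on $G \times \Gamma$. The $\Gamma$-coordinate of a walk will be a background that is never modified. It is needed in Section \ref{sec:tower}, and may be taken trivial on a first reading.

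\subsection{Chains and views}

\begin{definition}
A \emph{chain} of length $n$ is a sequence of \emph{sites} $(Z_j, \nu_j, \beta_j)$, $j \in [n]$, where $\nu_j$ is a mean on a set $Z_j$ and $\beta_j : Z_j \to \Gamma$ is a map. Its sample space consists of the tuples
\[ \big( (u_1,v_1), z_1, (u_2,v_2), z_2, \ldots, (u_n,v_n), z_n \big), \qquad (u_j,v_j) \in G \times \Gamma,\ z_j \in Z_j, \]
with the mean $\PP := \mu \times \nu_1 \times \mu \times \nu_2 \times \cdots \times \mu \times \nu_n$. We call $(u_j,v_j)$ the \emph{step} preceding the site $j$. A site is \emph{trivial} if $Z_j$ is a point and $\beta_j = 1$.

A \emph{labelling} is a sequence $\theta$ of maps $\theta_j : Z_j \to G$. We put
\begin{align*}
y^{\theta}_j &:= u_1 \theta_1(z_1) u_2 \cdots \theta_{j-1}(z_{j-1}) u_j, \\
b_j &:= v_1 \beta_1(z_1) v_2 \cdots \beta_{j-1}(z_{j-1}) v_j, \\
w^{\theta}_{ij} &:= u_{i+1} \theta_{i+1}(z_{i+1}) u_{i+2} \cdots \theta_{j-1}(z_{j-1}) u_j \qquad (i<j),
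\end{align*}
so that $y^{\theta}_j = y^{\theta}_i \, \theta_i(z_i) \, w^{\theta}_{ij}$.
\end{definition}

\begin{definition}
The \emph{view} from a set $A \subseteq [n]$ is the tuple $V^{\theta}_A$ consisting of $z_j$ and $b_j$ for $j \in A$, and of $w^{\theta}_{ij}$ for consecutive elements $i<j$ of $A$. An \emph{observable} of $A$ is an arbitrary map from $\prod_{j \in A} (Z_j \times \Gamma) \times G^{|A|-1}$ to a finite power of $G$. We apply observables to views.
\end{definition}

\begin{lemma}\label{lem:views}
\begin{enumerate}
\item The view $V^{\theta}_A$ does not depend on $(\theta_j)_{j \in A}$.
\item The tuple $\big( (y^{\theta}_{\min A})^{-1} y^{\theta}_j, b_j \big)_{j \in A}$ and the views $V^{\theta}_{A'}$ for $A' \subseteq A$ are functions of $V^{\theta}_A$. These functions depend on $\theta$ only through $(\theta_j)_{j \in A}$.
\item Let $C \subseteq [n]$. The joint law of the views $V^{\theta}_A$, $A \subseteq C$, does not change if the sites outside $C$ are deleted from the chain and from the labelling.
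\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2) are clear from the definitions. For (3), consider the sites strictly between some $j \in C$ and its predecessor in $C$, or all sites before $j$ if $j = \min C$. Multiply, in order, the steps adjacent to these sites and the elements $(\theta_i(z_i), \beta_i(z_i))$ at these sites. If there are no such sites, just take the step preceding $j$. The product has law $\mu * \kappa_1 * \mu * \cdots * \kappa_r * \mu$ for some means $\kappa_i$, and this equals $\mu$ by absorption. By \eqref{eq:push}, these products together with $(z_j)_{j \in C}$ are distributed as a sample point of the shorter chain, and this sample point has the same views.
\end{proof}

\subsection{Independence of the labelling}

\begin{theorem}\label{thm:overlap}
Consider a chain of length $n$, a partition $[n] = A \sqcup B$ into non-empty sets, and observables $f$ of $A$ and $g$ of $B$. Then for every $\varphi(x;y) \in \cL(G)$, the number
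\[ \PP \left( \models \varphi\big( f(V^{\theta}_A) ; g(V^{\theta}_B) \big) \right) \]
does not depend on the labelling $\theta$.
\end{theorem}

\begin{proof}
Call a maximal interval of $[n]$ contained in $A$ or in $B$ a \emph{run}. We use induction on the number $N$ of runs, for all chains, observables and formulas simultaneously. If $N = 2$, then neither view depends on $\theta$. So let $N \geq 3$.

A run $\{i, \ldots, j\}$ can be merged into a single site. Its parameter is the tuple $(z_i, (u_{i+1},v_{i+1}), \ldots, z_j)$ with the product mean, its $\Gamma$-value is $\beta_i(z_i) v_{i+1} \cdots v_j \beta_j(z_j)$, and its label is $\theta_i(z_i) u_{i+1} \cdots u_j \theta_j(z_j)$. The old views are functions of the new ones, and these functions do not involve $\theta$. So we may assume that $n = N$, that is, $A$ and $B$ alternate.

We can change a labelling first on $B$ and then on $A$. By symmetry, it is therefore enough to compare two labellings $\theta^{+}, \theta^{-}$ that agree on $A$. Let $p_{+}, p_{-}$ be the corresponding probabilities. If $N = 3$ and $B = \{1,3\}$, then both views are the same for $\theta^{+}$ and $\theta^{-}$, and we are done. In all other cases $|B| \leq \lceil N/2 \rceil$ for $N \geq 4$ and $|B| = 1$ for $N = 3$, so
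\begin{equation}\label{eq:runs}
|B| + 1 < N.
\end{equation}

Fix $m \geq 2$. We form a longer chain by replacing each site $j \in B$ with a block of $m$ consecutive copies of it, indexed by $(j,i)$ for $i \in [m]$. The copies are listed in the order $i = 1, \ldots, m$ in the first, third, fifth, \ldots\ block, and in the order $i = m, \ldots, 1$ in the other blocks. Let $B_i := \{(j,i) : j \in B\}$. For $\sigma \in \{\pm 1\}^m$, consider the labelling of the longer chain that agrees with $\theta^{\pm}$ on $A$ and with $\theta^{\sigma_i}$ on $B_i$. We write $V^{\sigma}$ for the views under this labelling, and put
\[ X^{\sigma} := f(V^{\sigma}_A), \qquad Y^{\sigma}_i := g(V^{\sigma}_{B_i}). \]
Applying Lemma \ref{lem:views}(3) with $C = A \cup B_i$, we get
\begin{equation}\label{eq:copy}
\PP\left( \models \varphi(X^{\sigma}; Y^{\sigma}_i) \right) = p_{\sigma_i}.
\end{equation}

Say that two random tuples from $G$ are \emph{equivalent} if every $\cL(G)$-formula holds of them with the same probability.

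\medskip

\noindent \textbf{Claim.} The tuples $\bar Y^{\sigma} = (Y^{\sigma}_1, \ldots, Y^{\sigma}_m)$, for $\sigma \in \{\pm 1\}^m$, are pairwise equivalent.

\begin{proof}
For $1 \leq k < m$ we partition the longer chain into two sets $C_k$ and $D_k$. Put $B_1, \ldots, B_k$ into $C_k$ and $B_{k+1}, \ldots, B_m$ into $D_k$. By the way the blocks are ordered, the one or two neighbors of a site in $A$ either all lie in $B_1$ or all lie in $B_m$. Put each site of $A$ on the side of its neighbors. The partition changes sides once inside each block and nowhere else, so it has $|B| + 1$ runs. By \eqref{eq:runs}, the inductive hypothesis applies to it.

By Lemma \ref{lem:views}(2) there are observables $F^{\sigma}_k$ of $C_k$ and $E^{\sigma}_k$ of $D_k$ with
\[ (Y^{\sigma}_i)_{i \leq k} = F^{\sigma}_k(V^{\sigma}_{C_k}), \qquad (Y^{\sigma}_i)_{i > k} = E^{\sigma}_k(V^{\sigma}_{D_k}), \]
where $F^{\sigma}_k$ depends only on $(\sigma_i)_{i \leq k}$, and $E^{\sigma}_k$ only on $(\sigma_i)_{i > k}$. By Lemma \ref{lem:views}(1), $V^{\sigma}_{C_k}$ depends only on $(\sigma_i)_{i > k}$, and $V^{\sigma}_{D_k}$ only on $(\sigma_i)_{i \leq k}$.

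It suffices to compare $\sigma$ and $\sigma'$ that differ in a single coordinate $l$. For $0 \leq k \leq m$ let
\[ H_k := (Y^{\sigma'}_1, \ldots, Y^{\sigma'}_k, Y^{\sigma}_{k+1}, \ldots, Y^{\sigma}_m), \]
so that $H_0 = \bar Y^{\sigma}$ and $H_m = \bar Y^{\sigma'}$. We have $H_{l-1} = H_l$, since $Y^{\sigma}_l = Y^{\sigma'}_l$ by Lemma \ref{lem:views}(1).

If $l > 1$, take $k = l-1$. The observables $(F^{\sigma}_k, E^{\sigma}_k)$ give $H_0$ under the labelling $\sigma$. They give $H_{l-1}$ under the labelling $\sigma'$, because $F^{\sigma}_k = F^{\sigma'}_k$ and $V^{\sigma'}_{D_k} = V^{\sigma}_{D_k}$. By induction, $H_0$ and $H_{l-1}$ are equivalent.

If $l < m$, take $k = l$. The observables $(F^{\sigma'}_k, E^{\sigma'}_k)$ give $H_m$ under the labelling $\sigma'$. They give $H_l$ under the labelling $\sigma$, because $V^{\sigma}_{C_k} = V^{\sigma'}_{C_k}$ and $E^{\sigma'}_k = E^{\sigma}_k$. By induction, $H_l$ and $H_m$ are equivalent. Hence so are $H_0$ and $H_m$.
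\end{proof}

Let $R$ and $r_m$ be as in Fact \ref{fact:VC}(2), and let $\bar Y := \bar Y^{(1, \ldots, 1)}$. For fixed $\sigma$, the function $R(\sigma, \cdot)$ takes finitely many values, each on an $\cL(G)$-definable set. By \eqref{eq:copy} and the claim,
\[ \frac{1}{m} \sum_{i=1}^{m} \sigma_i \, p_{\sigma_i} \leq \EE\, R(\sigma, \bar Y^{\sigma}) = \EE\, R(\sigma, \bar Y). \]
Averaging over $\sigma$ gives $(p_{+} - p_{-})/2 \leq r_m$. As $m$ is arbitrary, $p_{+} \leq p_{-}$. Exchanging $\theta^{+}$ and $\theta^{-}$ we conclude that $p_{+} = p_{-}$.
\end{proof}

\section{Congruence of random walks}\label{sec:congruence}

We now use Theorem \ref{thm:overlap} to produce elements of $G$. We let $G$ act on $G \times \Gamma$ by left multiplication in the first coordinate.

\begin{definition}
A \emph{statistic} is a $G$-equivariant map $\tau : (G \times \Gamma)^m \to G$, for some $m \geq 1$. Given a finite family $\mathbf{y} = (y_j, b_j)_{j \in J}$ in $G \times \Gamma$ and $\omega \in J^m$, we write $\mathbf{y}_{\omega}$ for the corresponding $m$-tuple. We let $\tau[\mathbf{y}]$ be the law of $\tau(\mathbf{y}_{\omega})$ for $\omega$ chosen uniformly from $J^m$.
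\end{definition}

Thus $\tau[\mathbf{y}]$ is a finitely supported probability measure on $G$, and $\tau[g\mathbf{y}] = g \, \tau[\mathbf{y}]$. Statistics are not required to be definable. Adding dummy arguments does not change $\tau[\mathbf{y}]$, so finitely many statistics may be assumed to have the same arity. For a labelled chain and a set of sites $J$, we put $\mathbf{y}^{\theta}_J := (y^{\theta}_j, b_j)_{j \in J}$.

\begin{proposition}\label{prop:congruence}
Let $\tau_1, \ldots, \tau_k$ be statistics, $\Delta$ a finite set of formulas, and $\delta > 0$. There is $N_0$ such that the following holds. Consider any chain, any sets of sites $J^{-}, J^{+}$ of size at least $N_0$, and any labellings $\theta, \theta'$ with $\theta_j = \theta'_j = 1$ for all $j \in J^{-} \cup J^{+}$. Then with $\PP$-probability at least $1 - \delta$ there is $g \in G$ such that
\[ d_{\Delta}\big( \tau_l[\mathbf{y}^{\theta}_{J^{\pm}}],\ g \, \tau_l[\mathbf{y}^{\theta'}_{J^{\pm}}] \big) \leq \delta \quad \text{for all } l \in [k] \text{ and both signs.} \]
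\end{proposition}

\begin{proof}
Let $m$ be the common arity, $\eta := \delta/(12k+1)$, $s := s(\Delta, \eta)$ and $N_0 \geq (2sm)^2/\eta$. In addition to a sample point of the chain, choose tuples
\[ \omega^{\pm}_1, \ldots, \omega^{\pm}_s,\ \xi^{\pm}_1, \ldots, \xi^{\pm}_s \in (J^{\pm})^m \]
uniformly and independently. We write $\Pr$ for the joint probability. Finite averages commute with means, so it can be computed by fixing either the sample point or the tuples first. For $\zeta \in \{\theta, \theta'\}$ define the following tuples of length $s$ from $G$:
\[ P^{\pm}_l := \big( \tau_l(\mathbf{y}^{\theta}_{\omega^{\pm}_i}) \big)_{i \in [s]}, \qquad Q^{\zeta, \pm}_l := \big( \tau_l(\mathbf{y}^{\zeta}_{\xi^{\pm}_i}) \big)_{i \in [s]}. \]
Let $P$ and $Q^{\zeta}$ be their concatenations over $l$ and the two signs. Let $\chi(P,Q)$ be an $\cL$-formula expressing
\[ \exists g \ \bigwedge_{l, \pm} d_{\Delta}\big( \Av(P^{\pm}_l),\ g \Av(Q^{\pm}_l) \big) \leq 2\eta. \]
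Its truth value is unchanged if $P$ and $Q$ are left translated by two arbitrary elements.

Let $\mathcal{E}$ be the event that, for all $l$, $\zeta$ and both signs, $\Av(P^{\pm}_l)$ is within $\eta$ of $\tau_l[\mathbf{y}^{\theta}_{J^{\pm}}]$ and $\Av(Q^{\zeta,\pm}_l)$ is within $\eta$ of $\tau_l[\mathbf{y}^{\zeta}_{J^{\pm}}]$ with respect to $d_{\Delta}$. Fixing the sample point first, Fact \ref{fact:VC}(1) gives $\Pr(\mathcal{E}) \geq 1 - 6k\eta$. On $\mathcal{E}$ the formula $\chi(P, Q^{\theta})$ holds, with $g = 1$.

Now fix the tuples first. Let $B$ be the set of sites occurring in some $\xi^{\pm}_i$, and $A$ its complement. By the choice of $N_0$, with probability at least $1 - \eta$ all sites occurring in the $\omega^{\pm}_i$ lie in $A$. Assume that this is so. By Lemma \ref{lem:views}(2) and equivariance, there is an observable $f$ of $A$ with
\[ (y^{\theta}_{\min A})^{-1} P = f(V^{\theta}_A) = f(V^{\theta'}_A), \]
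where the second equality holds because $\theta$ and $\theta'$ agree on $B$. For the same reason there is a single observable $f'$ of $B$ with $(y^{\zeta}_{\min B})^{-1} Q^{\zeta} = f'(V^{\zeta}_B)$ for both values of $\zeta$. By Theorem \ref{thm:overlap}, $\chi(P, Q^{\theta'})$ and $\chi(P, Q^{\theta})$ have the same $\PP$-probability.

It follows that $\Pr(\chi(P, Q^{\theta'})) \geq 1 - 6k\eta - \eta$. So $\mathcal{E}$ and $\chi(P,Q^{\theta'})$ both hold with probability at least $1 - (12k+1)\eta = 1 - \delta$. When they do, a witness $g \in G$ for $\chi(P, Q^{\theta'})$ satisfies the required inequalities, with error at most $4\eta \leq \delta$. The existence of such a $g$ is an event that depends only on the sample point of the chain, so it has $\PP$-probability at least $1 - \delta$.
\end{proof}

\section{Constructing the two subgroups}\label{sec:construction}

\subsection{A tower of statistics}\label{sec:tower}

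We construct statistics each of which takes most of its values in one coset of the approximate stabilizer of the preceding ones. The new statistic is an element that carries an auxiliary walk onto the given one. The auxiliary walk is then made part of the background.

\begin{proposition}\label{prop:tower}
Let $\mu_0$ be an absorbing mean on $G$, $\Delta$ a finite set of formulas, $\delta > 0$ and $k \geq 1$. There are a group $\Gamma$, an absorbing mean $\mu$ on $G \times \Gamma$ with first marginal $\mu_0$, statistics $\tau_1, \ldots, \tau_k$ with $\tau_1(y,b) = y$, and a number $N_1$ with the following property.

Let $\mathbf{y}$ be the $\mu$-walk of any length $n$, let $J \subseteq [n]$ with $|J| \geq N_1$, and put $\alpha_l := \tau_l[\mathbf{y}_J]$. Then with probability at least $1 - k\delta$ there are $g_2, \ldots, g_k \in G$ such that for $2 \leq l \leq k$,
\begin{equation}\label{eq:tower}
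\alpha_l \left( \left\{ x \in G : d_{\Delta}(x g_l^{-1} \alpha_i, \alpha_i) \leq \delta \text{ for all } i < l \right\} \right) \geq 1 - \delta.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $k$. For $k = 1$ take $\Gamma$ trivial and $\mu = \mu_0$. Assume that $\Gamma, \mu, \tau_1, \ldots, \tau_k$ and $N_1$ have been found, with all $\tau_i$ of arity $m$. Let $\eta := \delta/(6k)$ and $s := s(\Delta, \eta)$.

Put $\Gamma' := G \times \Gamma$, and define $\iota : G \times \Gamma \to G \times \Gamma'$ by $\iota(u,v) := (u,u,v)$. Choose an absorbing mean $\nu$ on $G \times \Gamma'$ and let
\[ \mu' := \iota_{*}\mu * \nu * \iota_{*}\mu. \]
It is absorbing by Lemma \ref{lem:absorbing}(2). As $\mu$ is absorbing, forgetting the middle coordinate sends $\mu'$ to $\mu$. We regard $\tau_1, \ldots, \tau_k$ as statistics for $\Gamma'$ that ignore the middle coordinate. Then the first marginal of $\mu'$ is $\mu_0$, and the conclusion for $l \leq k$ remains true for the $\mu'$-walk.

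Next we define $\tau_{k+1}$, of arity $sm$. Given $sm$ triples $(y,y',b) \in G \times \Gamma'$, divide them into $s$ groups of size $m$. Let $\hat\alpha_i$ be the average of the point masses at the $s$ values of $\tau_i$ on these groups, computed from the coordinates $(y,b)$. Let $\hat\alpha'_i$ be the same average computed from the coordinates $(y',b)$. The value of $\tau_{k+1}$ is to be some $x \in G$ with
\begin{equation}\label{eq:choice}
d_{\Delta}(\hat\alpha_i, x \hat\alpha'_i) \leq 3\eta \quad \text{for all } i \in [k],
\end{equation}
if there is one, and the $y$-coordinate of the first triple otherwise. Translating all $y$-coordinates by $h$ translates the solution set of \eqref{eq:choice} by $h$. So we can make the choice for the inputs whose first $y$-coordinate is $1$, and extend it equivariantly.

Let $(y_t, y'_t, b_t)_{t \in [n]}$ be the $\mu'$-walk, let $J \subseteq [n]$, and put
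\[ \alpha_i := \tau_i[(y_t,b_t)_{t \in J}], \qquad \alpha'_i := \tau_i[(y'_t,b_t)_{t \in J}] \qquad (i \in [k]). \]
Consider the chain of length $2n$, for the group $\Gamma$ and the mean $\mu$, whose even sites are trivial and whose odd sites have $Z_j = G \times G \times \Gamma$, mean $\nu$, and $\beta_j$ the third projection. Let $\theta$ and $\theta'$ be the first and the second projection at the odd sites, and $1$ at the even sites. By the definition of $\mu'$, the sequence $(y^{\theta}_{2t}, y^{\theta'}_{2t}, b_{2t})_{t \in [n]}$ computed in this chain has the law of the $\mu'$-walk. We apply Proposition \ref{prop:congruence} with error $\eta$ and $J^{-} = J^{+} = \{2t : t \in J\}$. If $|J|$ exceeds a bound independent of $n$, then with probability at least $1 - \eta$ there is $g \in G$ with
\[ d_{\Delta}(\alpha_i, g \alpha'_i) \leq \eta \quad \text{for all } i \in [k]. \]

Fix a realization of the walk for which such a $g$ exists, and evaluate $\tau_{k+1}$ on $sm$ triples indexed by independent uniform elements of $J$. By Fact \ref{fact:VC}(1), with probability at least $1 - 2k\eta \geq 1 - \delta$ each $\hat\alpha_i$ is within $\eta$ of $\alpha_i$ and each $\hat\alpha'_i$ is within $\eta$ of $\alpha'_i$. In this case $g$ is a solution of \eqref{eq:choice}, hence so is the value $x$ of $\tau_{k+1}$. Therefore $d_{\Delta}(\alpha_i, x\alpha'_i) \leq 5\eta$, and
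\[ d_{\Delta}(x g^{-1} \alpha_i, \alpha_i) \leq d_{\Delta}(x g^{-1}\alpha_i, x\alpha'_i) + d_{\Delta}(x \alpha'_i, \alpha_i) \leq 6\eta \leq \delta. \]
This is \eqref{eq:tower} for $l = k+1$, with $g_{k+1} := g$. The total probability of failure is at most $k\delta + \eta \leq (k+1)\delta$.
\end{proof}

\subsection{The finitary decomposition}

For the rest of the section we fix a minimal left ideal $I$ of $\Mfs$ and $\rho \in \ex(I)$. Such a $\rho$ exists by the Krein--Milman theorem.

\begin{theorem}\label{thm:finite}
Let $\Delta \subseteq \cL$, $\Psi \subseteq \cL_x(G)$ and $F \subseteq G$ be finite, $k \geq 1$ and $\varepsilon > 0$. There are finitely supported probability measures $\lambda^{\pm}_1, \ldots, \lambda^{\pm}_k$ on $G$ such that the sets
\[ S^{\pm}_l := \left\{ h \in G : d_{\Delta}(h\lambda^{\pm}_i, \lambda^{\pm}_i) \leq \varepsilon \text{ for all } i \leq l \right\} \]
satisfy:
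\begin{enumerate}
\item $F \subseteq S^{-}_k S^{+}_k$;
\item $\lambda^{\pm}_{l+1}(S^{\pm}_l) \geq 1 - \varepsilon$ for all $1 \leq l < k$;
\item $|\lambda^{+}_1(\psi) - \rho(\psi)| \leq \varepsilon$ for all $\psi \in \Psi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $0 < \delta \leq \varepsilon$ with $(2k + |F| + 1)\delta < 1$. By Lemma \ref{lem:absorbing}(3) there is an absorbing mean $\mu_0$ on $G$ with $\pi(\mu_0) = \rho$. Let $\Gamma, \mu, \tau_1, \ldots, \tau_k$ be given by Proposition \ref{prop:tower}. For large $N$, consider the chain with $2N+1$ trivial sites. Under the labelling that is identically $1$, it gives the $\mu$-walk $\mathbf{y} = (y_t,b_t)_{t \in [2N+1]}$. Put
\[ J^{-} := [N], \qquad J^{+} := \{N+2, \ldots, 2N+1\}, \qquad a := y_{N+1}, \qquad \alpha^{\pm}_l := \tau_l[\mathbf{y}_{J^{\pm}}]. \]

For $c \in F$, consider the labelling that is $c$ at the site $N+1$ and $1$ elsewhere. It leaves $y_t$ unchanged for $t \in J^{-}$, and replaces it by $aca^{-1}y_t$ for $t \in J^{+}$. By Proposition \ref{prop:congruence}, with probability at least $1 - \delta$ there is $e_c \in G$ with
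\begin{equation}\label{eq:ec}
d_{\Delta}(\alpha^{-}_l, e_c \alpha^{-}_l) \leq \delta, \qquad d_{\Delta}(\alpha^{+}_l, e_c a c a^{-1} \alpha^{+}_l) \leq \delta \qquad (l \in [k]).
\end{equation}
By Proposition \ref{prop:tower}, with probability at least $1 - 2k\delta$ there are $g^{\pm}_2, \ldots, g^{\pm}_k$ satisfying \eqref{eq:tower} for $\alpha^{\pm}_1, \ldots, \alpha^{\pm}_k$. Finally, $a^{-1}\alpha^{+}_1$ is the average of the elements $a^{-1}y_t$, $t \in J^{+}$, and these form a $\mu_0$-walk. By Lemma \ref{lem:LLN} and Chebyshev's inequality, if $N$ is large then with probability at least $1 - \delta$ the measure $a^{-1}\alpha^{+}_1$ is within $\varepsilon$ of $\rho$ on every $\psi \in \Psi$.

By the choice of $\delta$, all of these events occur at some sample point, which we fix. Let $g^{\pm}_1 := a$, and define
\[ \lambda^{\pm}_l := a^{-1} \alpha^{\pm}_l (g^{\pm}_l)^{-1} a. \]
Then $\lambda^{+}_1 = a^{-1}\alpha^{+}_1$, which gives (3). As $d_{\Delta}$ is invariant on both sides, for all $h \in G$ we have
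\[ d_{\Delta}(a^{-1} h a \, \lambda^{\pm}_i, \lambda^{\pm}_i) = d_{\Delta}(h \alpha^{\pm}_i, \alpha^{\pm}_i). \]
So (2) is a restatement of \eqref{eq:tower}. By \eqref{eq:ec}, $a^{-1} e_c^{-1} a \in S^{-}_k$ and $a^{-1} e_c a c \in S^{+}_k$. The product of these two elements is $c$, which gives (1).
\end{proof}

\subsection{Passing to the limit}

\begin{theorem}\label{thm:main}
There are generically stable measures $\lambda^{\pm}_l \in \mathfrak{M}_x(\cG)$, $l \geq 1$, such that the groups $B^{\pm} := \bigcap_{l \geq 1} \stab(\lambda^{\pm}_l)$ have the following properties:
\begin{enumerate}
\item $B^{-}$ and $B^{+}$ are type-definable over a set of size at most $|T|$;
\item $B^{-}$ and $B^{+}$ are definably amenable;
\item $G \subseteq B^{-} B^{+}$;
\item $\lambda^{+}_1|_G = \rho|_G$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the directed set of all quadruples $i = (\Delta_i, \Psi_i, F_i, k_i)$ as in Theorem \ref{thm:finite}, and an ultrafilter $\cU$ on it containing every set $\{i : i \geq i_0\}$. For each $i$, apply Theorem \ref{thm:finite} with $\varepsilon = 1/k_i$ to obtain $\lambda^{\pm}_{l,i}$ and $S^{\pm}_{l,i}$ for $l \leq k_i$. Let $\lambda^{\pm}_{l,i} := \delta_1$ for $l > k_i$. We identify the ultrapower $G^{*} := G^{\cU}$ with a small model $G \preceq G^{*} \prec \cG$. The two signs are treated in the same way, and we omit them when possible.

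For each pair $p = (\Delta, r)$, with $\Delta \subseteq \cL$ finite and $r \geq 2$ an integer, Fact \ref{fact:VC}(1) provides tuples $\bar a_{l,p,i}$ from $G$, of a length depending only on $p$, with
\begin{equation}\label{eq:approx}
d_{\Delta}(\Av(\bar a_{l,p,i}), \lambda_{l,i}) \leq 1/r.
\end{equation}
Let $\bar a_{l,p}$ be the corresponding tuple from $G^{*}$. If $p' = (\Delta', r')$ with $\Delta' \supseteq \Delta$, then $d_{\Delta}(\Av(\bar a_{l,p}), \Av(\bar a_{l,p'})) \leq 1/r + 1/r'$ by {\L}o\'s's theorem. So the measures $\Av(\bar a_{l,p})$ converge to some $\lambda_l \in \mathfrak{M}_x(\cG)$ with
\begin{equation}\label{eq:limit}
d_{\Delta}(\Av(\bar a_{l,p}), \lambda_l) \leq 1/r.
\end{equation}
This uniform approximation shows that $\lambda_l$ is definable over and finitely satisfiable in $G^{*}$, hence generically stable. Comparing \eqref{eq:approx} and \eqref{eq:limit} as $r \to \infty$, for every formula $\psi(x;w)$ and every $c = [c_i]$ from $G^{*}$ we get
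\begin{equation}\label{eq:los}
\lambda_l(\psi(x;c)) = \lim_{\cU} \lambda_{l,i}(\psi(x;c_i)).
\end{equation}
In particular, (4) follows from Theorem \ref{thm:finite}(3).

Let $\vartheta_p(x; \bar a)$ be a formula expressing $d_{\Delta}(x \Av(\bar a), \Av(\bar a)) \leq 3/r$. By \eqref{eq:limit}, every $h \in \stab(\lambda_l)$ satisfies $\vartheta_p(x; \bar a_{l,p})$, and every $h$ satisfying this formula has $d_{\Delta}(h\lambda_l, \lambda_l) \leq 5/r$. So $\stab(\lambda_l)$ is defined by the formulas $\vartheta_p(x; \bar a_{l,p})$ for all $p$. This proves (1).

Fix $l$ and $p = (\Delta,r)$. If $\Delta_i \supseteq \Delta$, $k_i \geq r$ and $l \leq l' \leq k_i$, then \eqref{eq:approx} gives
\begin{equation}\label{eq:inclusion}
S_{l',i} \subseteq \vartheta_p(G; \bar a_{l,p,i}).
\end{equation}
For $c \in G$ and $\cU$-almost all $i$, Theorem \ref{thm:finite}(1) gives $c = h^{-}_i h^{+}_i$ with $h^{\pm}_i \in S^{\pm}_{k_i,i}$. By \eqref{eq:inclusion} and {\L}o\'s's theorem, the elements $[h^{\pm}_i] \in G^{*}$ lie in $B^{\pm}$, and their product is $c$. This proves (3).

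Finally, Theorem \ref{thm:finite}(2) together with \eqref{eq:los} and \eqref{eq:inclusion} shows that
\[ \lambda_{l'+1}(\vartheta_p(x; \bar a_{l,p})) = 1 \quad \text{whenever } l' \geq l. \]
Let $\lambda_{\infty}$ be a cluster point of the sequence $(\lambda_l)_{l \geq 1}$ in the compact space $\mathfrak{M}_x(\cG)$. Then $\lambda_{\infty}$ gives measure one to every $\vartheta_p(x; \bar a_{l,p})$, so it concentrates on $B$. Every $h \in B$ fixes every $\lambda_l$, so it fixes $\lambda_{\infty}$. This proves (2).
\end{proof}

\section{Minimal left ideals and examples}\label{sec:consequences}

For $\SL_2(\mathbb{R})$, the amenable group of rotations acts transitively on the projective line. The following is a version of this fact for an arbitrary NIP group, in which the role of the projective line is played by the extreme points of a minimal left ideal.

\begin{corollary}\label{cor:ideal}
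Let $I$ be a minimal left ideal of $\Mfs$. There are type-definable, definably amenable subgroups $B^{-}, B^{+}$ with $G \subseteq B^{-}B^{+}$, and a $B^{+}$-invariant generically stable measure $\lambda$, such that
\[ \left\{ \rho'|_G : \rho' \in \ex(I) \right\} \subseteq \left\{ (h\lambda)|_G : h \in B^{-} \right\}. \]
\end{corollary}

\begin{proof}
Choose $\rho \in \ex(I)$, apply Theorem \ref{thm:main}, and let $\lambda := \lambda^{+}_1$. Denote the set on the right by $K$. Let $G^{*} \succeq G$ be a small model over which $\lambda$ is definable and $B^{-}$ is type-definable. The map $\tp(h/G^{*}) \mapsto (h\lambda)|_G$ is continuous, so $K$ is compact. If $g = h^{-}h^{+} \in G$ with $h^{\pm} \in B^{\pm}$, then
\[ (g\rho)|_G = (g\lambda)|_G = (h^{-}\lambda)|_G \in K. \]
By Fact \ref{fact:semigroup}(1), $I = \Mfs * \rho$ is the closed convex hull of the orbit $G\rho$. By Fact \ref{fact:choquet}(2), $\ex(I) \subseteq \overline{G\rho}$, and the result follows.
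\end{proof}

The next corollary may be compared with the double ergodicity of Poisson boundaries \cite{Kai}. Here the pairs lie in a single orbit, so every invariant of pairs is constant on them, with no exceptional set.

\begin{corollary}\label{cor:double}
Suppose that $\cG$ acts definably on a non-empty definable set $X$. There are generically stable measures $\nu^{-}, \nu^{+}$ on $X$ such that the pairs $(g\nu^{-}, g'\nu^{+})$, for $g, g' \in G$, all lie in one orbit of the diagonal action of $\cG$.
\end{corollary}

\begin{proof}
Fix $a \in X$ and let $\nu^{\pm}$ be the push-forward of $\lambda^{\pm}_1$ under $x \mapsto x \cdot a$. It is generically stable and $B^{\pm}$-invariant. If $g^{-1}g' = h^{-}h^{+}$ with $h^{\pm} \in B^{\pm}$, then $(g\nu^{-}, g'\nu^{+}) = gh^{-} \cdot (\nu^{-}, \nu^{+})$.
\end{proof}

\begin{example}\label{ex:SL2}
Let $\mathcal{R} \succ \mathbb{R}$ be a saturated real closed field, $\cG = \SL_2(\mathcal{R})$ and $G = \SL_2(\mathbb{R})$. Choose points $\xi^{+} \in \mathrm{P}^1(\mathbb{R})$ and $\xi^{-} \in \mathrm{P}^1(\mathcal{R}) \setminus \mathrm{P}^1(\mathbb{R})$, and let $B^{\pm}$ be their stabilizers. These groups are solvable, hence definably amenable. As $B^{-}$ is transitive on the complement of $\xi^{-}$,
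\[ B^{-}B^{+} = \{ g \in \cG : g\xi^{+} \neq \xi^{-} \}. \]
This big cell is a proper subset of $\cG$, and it contains $G$.
\end{example}

\begin{example}\label{ex:free}
Theorem \ref{thm:intro} fails without NIP. Let $G$ be the free group of rank two with all relations named, and $\cG$ a monster model. Any two non-commuting $h_1, h_2 \in G$ freely generate a subgroup, so there are pairwise disjoint sets $A_1, \ldots, A_4$ with $G = A_1 \cup h_1A_2 = A_3 \cup h_2A_4$. These sets are uniformly definable from $h_1, h_2$, so the same holds in $\cG$. Hence no Keisler measure is fixed by two non-commuting elements, and every definably amenable subgroup of $\cG$ is abelian. A homomorphism from $G$ onto the alternating group of degree five is definable, and maps a product of two abelian subgroups of $\cG$ to a set of at most $25$ out of $60$ elements. So no such product contains $G$.
\end{example}

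The subgroups in Theorem \ref{thm:main} depend on $G$, and the proof does not treat them symmetrically, since the past and the future of a walk are integrated in a fixed order. This leaves the following questions open.

\begin{question}
Can $B^{-}$ and $B^{+}$ always be chosen conjugate, as in Example \ref{ex:SL2}?
\end{question}

\begin{question}
For which NIP groups can $B^{-}$ and $B^{+}$ be chosen so that $\cG = B^{-}B^{+}$? When can $B^{-}$ be chosen to have finitely satisfiable generics?
\end{question}

\end{document}
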